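\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CP}{{\mathbb C}P}
\newcommand{\wS}{\widetilde\Sigma}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title[Algebraic minimal surfaces]
{Algebraic minimal surfaces in spheres and complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed minimal surface of negative Euler characteristic in $S^n$ or $\CP^n$ is real algebraic if and only if it is superminimal. More generally, every algebraic piece of a minimal surface in these spaces continues to a closed branched superminimal surface or to an immersed minimal torus. The proof uses the Grassmannian model of loop groups to replace the surface by a holomorphic curve in a projective Hilbert space, whose metric extends meromorphically to two complex variables. In the case of $S^3$, it follows that no closed minimal surface of genus at least two is algebraic, and that the only closed embedded algebraic surfaces of constant mean curvature are round spheres and products of circles.
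\end{abstract}

\maketitle

\section{Introduction}

We study the question of which minimal surfaces in the sphere $S^n$ and in the complex projective space $\CP^n$ are real algebraic. It originates with W.-Y. Hsiang \cite{Hsiang}, who began the study of minimal cones defined by polynomials and asked whether all closed minimal hypersurfaces of spheres are algebraic. Soon afterwards, H. B. Lawson \cite{Lawson} found algebraic minimal tori and Klein bottles of arbitrarily high degree in $S^3$, given by the equations $\operatorname{Im}(z_1^k\bar z_2^{\,l})=0$. In the same paper he constructed embedded minimal surfaces of every genus, and many more have been found since (for instance \cite{KY,KPS}). Rotational tori are given by quadratures, so their algebraicity can be tested directly. The surfaces of higher genus come from existence theorems, and no such test is available for them.

Previous work on algebraic minimal surfaces in $S^3$ has mostly proceeded degree by degree. O. Perdomo \cite{Perdomo} and, by a local argument, J. S. Wang \cite{Wang} showed that the only irreducible cubic example is Lawson's. For cubic cones in higher dimensions, see \cite{NTV}. In $\R^3$, J. L. Barbosa and M. do Carmo \cite{BdC} proved that spheres and cylinders are the only regular algebraic surfaces of nonzero constant mean curvature. In higher codimension there is a large supply of algebraic examples, namely the closed \emph{superminimal} surfaces of E. Calabi \cite{Calabi67} and of J. Eells and J. C. Wood \cite{EW}. R. Bryant \cite{Bryant} showed that they exist in $S^4$ in every genus. To our knowledge, it has remained open whether there are any other algebraic examples of genus at least two, even among embedded surfaces in $S^3$.

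Our starting point is an idea of R. Pacheco and M. U. Rehman \cite{PR}, which rests on the loop group theory of K. Uhlenbeck \cite{Uhlenbeck} and G. Segal \cite{Segal}. They observe that a harmonic two-sphere in $\U(N)$ induces the same metric as the holomorphic curve attached to it by the Grassmannian model \cite[Lemma 3.1]{PR}. They then obtain rigidity results for constant curvature from the Pl\"ucker embedding and from algebra in $\C[z,\bar z]$. In higher genus the curve lives on the universal cover and in infinite dimensions, but the identity of metrics survives (Lemma \ref{lem:metric}). It gives the metric a global meromorphic extension in two variables, and this extension controls the monodromy (Lemma \ref{lem:rigidity}). Polarization of this kind is due to Calabi \cite{Calabi53}; for its use in questions of algebraicity, see N. Mok \cite{Mok}. The main new step is Theorem \ref{thm:abelian}: if the metric is algebraic and the curve has a singular point in the sense of Definition \ref{def:regular}, then the monodromy is virtually abelian. Lemma \ref{lem:killing} shows that abelian monodromy in turn excludes singular points. That lemma adapts the method of formal Killing fields of \cite{BFPP,BP}. For surfaces in $S^3$, abelian monodromy in higher genus was treated earlier by S. Heller \cite{Heller} and in the thesis of A. Gerding.

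In Theorem \ref{thm:closed} we prove that a closed minimal surface of negative Euler characteristic in $S^n$ or $\CP^n$ is algebraic if and only if it is superminimal. Theorem \ref{thm:local} requires no global hypothesis: an algebraic minimal surface continues to a closed branched superminimal surface or to an immersed minimal torus. Section \ref{sec:three} answers Hsiang's question completely for embedded surfaces in $S^3$, where only the great sphere and the Clifford torus are algebraic (Corollary \ref{cor:S3}), and gives the corresponding classification for constant mean curvature (Theorem \ref{thm:cmc}). We do not determine which immersed minimal tori are algebraic.

\section{Preliminaries}\label{sec:prelim}

All surfaces are connected. A complex-valued real-analytic function of real variables $x_1,x_2$ is \emph{algebraic} if it is algebraic over $\C(x_1,x_2)$. A field generated over $\C(x_1,x_2)$ by algebraic functions is stable under $\partial/\partial x_1$ and $\partial/\partial x_2$. A real-analytic surface in $\R^d$ is \emph{algebraic} if it lies in a real algebraic set of dimension two. By analyticity, it suffices to check this on an open piece. Near an immersed point of such a surface, two of the coordinate functions are local coordinates and the others are algebraic functions of them.

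We regard $\CP^n$ as a real algebraic set of Hermitian matrices, by identifying a line $L$ with the orthogonal projection $\pi_L$. The map $S^n\to\CP^n$, $x\mapsto\C x$, is a totally geodesic isometric immersion. A surface in $S^n$ is minimal, or algebraic, exactly when its image in $\CP^n$ is.

Let $\Sigma$ be a Riemann surface, with universal cover $\wS$ and deck group $\Gamma$. Let $A$ be a smooth $\mathfrak{gl}(N,\C)$-valued $(1,0)$-form on $\Sigma$, locally $A=A_\zeta d\zeta$, such that the connections
\begin{equation}\label{eq:family}
d_\lambda=d+\alpha_\lambda,\qquad \alpha_\lambda=(\lambda^{-1}-1)A+(1-\lambda)A^*,\qquad\lambda\in S^1,
\end{equation}
are all flat. Setting $\nabla=d-A+A^*$, we have $d_\lambda=\nabla+\lambda^{-1}A-\lambda A^*$, and flatness gives
\begin{equation}\label{eq:holA}
\nabla_{\bar\zeta}A_\zeta=0 .
\end{equation}
Let $\Omega\U(N)$ be the group of smooth loops in $\U(N)$ which equal $I$ at $\lambda=1$. Integrating $\Psi^{-1}d\Psi=\alpha_\lambda$ gives an \emph{extended solution} $\Psi:\wS\to\Omega\U(N)$. Its value at $\lambda=-1$ is a harmonic map \cite{Uhlenbeck}, so $A$ is real-analytic. The \emph{monodromy} is the homomorphism $\rho:\Gamma\to\Omega\U(N)$ defined by $\Psi\circ\gamma=\rho(\gamma)\Psi$.

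We need the following facts about the \emph{Grassmannian model} \cite[Chapters 7 and 8]{PS}. Let $\mathcal H=L^2(S^1,\C^N)$, and let $\mathcal H_+$ be its Hardy subspace. The restricted Grassmannian $\Gr(\mathcal H)$ is a complex Hilbert manifold, whose tangent space at $W$ consists of the Hilbert--Schmidt operators $W\to W^\perp$. The map $g\mapsto g\mathcal H_+$ from $\Omega\U(N)$ to $\Gr(\mathcal H)$ is smooth and injective. The \emph{Pl\"ucker embedding} is an injective holomorphic map from $\Gr(\mathcal H)$ to the projective space of a Hilbert space $\mathfrak H$. It pulls back the Fubini--Study metric, with potential $\log\|v\|^2$, to the Hilbert--Schmidt metric.

We shall also use the removable singularity theorem \cite[Theorem 3.6]{SU}: a harmonic map of finite energy from a punctured disc to a compact manifold extends smoothly over the puncture.

\subsection{Harmonic maps into complex projective spaces}\label{sec:cpn}

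For the theory of harmonic sequences used here, see \cite{Burstall,BW}. Let $\phi:\Sigma\to\CP^n$ be harmonic, viewed as a line subbundle $L_0$ of $\Sigma\times\C^N$ with $N=n+1$. Its Gauss bundles are defined inductively: $L_{j+1}$ is the image of $s\mapsto\pi_{L_j}^\perp\partial_\zeta s$ on sections of $L_j$, extended over isolated zeros. The map $\phi$ is \emph{isotropic} if $L_j\perp L_0$ for all $j\geq1$. A nonconstant isotropic harmonic map is a branched minimal immersion, and is called \emph{superminimal}. We use the same word for surfaces in $S^n$ and, by passing to the orientable double cover, for nonorientable surfaces. In $S^3$ the superminimal surfaces are the totally geodesic ones.

By \cite{EW}, an isotropic harmonic map is either a holomorphic curve $\Sigma\to\CP^n$ or one of the Gauss bundles of such a curve. If $\Sigma$ is closed, the entries of $\pi_{L_0}$ are therefore rational expressions in meromorphic functions on $\Sigma$ and their conjugates. Hence
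\begin{equation}\label{eq:super}
\text{closed branched superminimal surfaces are algebraic.}
\end{equation}

Suppose that $\phi$ is not isotropic, and let $k\geq2$ be the least positive integer such that $L_k\not\perp L_0$. Then $L_0,\dots,L_{k-1}$ are mutually orthogonal. Put $E_j=L_j$ for $0\leq j\leq k-2$, let $E_{k-1}$ be the orthogonal complement of their sum, and write $\pi_j=\pi_{E_j}$, with indices modulo $k$. These bundles form a cyclic diagram
\[
E_0\longrightarrow E_1\longrightarrow\cdots\longrightarrow E_{k-1}\longrightarrow E_0,
\]
in the sense that $\partial_\zeta$ takes sections of $E_j$ to sections of $E_j\oplus E_{j+1}$. Define
\begin{equation}\label{eq:A}
A=\sum_j\pi_{j+1}(\partial\pi_j)\pi_j .
\end{equation}
Then $\nabla=d-A+A^*$ preserves each $E_j$, and in particular
\begin{equation}\label{eq:dpi}
d\pi_0=[A-A^*,\pi_0].
\end{equation}
The connections \eqref{eq:family} are flat. For $k\geq3$ this follows by splitting the equation $d^2=0$ according to the cyclic grading, and for $k=2$ it is the harmonic map equation.

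By \eqref{eq:holA}, $q=\frac1k\tr A^k$ is a holomorphic differential of degree $k$. It is the scalar by which $A^k$ acts on $E_0$, and $q\not\equiv0$ by the choice of $k$. Each summand in \eqref{eq:A} has rank at most one. Hence, wherever $q\neq0$, the form $A$ is diagonalizable, and its nonzero eigenvalues are the $k$-th roots of $q$, each occurring once.

\section{Reduction to holomorphic curves in projective Hilbert space}\label{sec:reduction}

In this section and the next, $\Sigma$ is a closed Riemann surface with a flat family \eqref{eq:family} and a holomorphic $1$-form $\omega\not\equiv0$. We write
\[
\omega=dz\ \text{ on }\wS,\qquad A=a\,\omega .
\]
The matrix function $a$ and the vector fields $\partial_z,\partial_{\bar z}$ are defined away from the zeros of $\omega$. Each $p\in\wS$ is the centre of a coordinate $\zeta$ in which $z=z(p)+\zeta^m$, for some $m\geq1$. Let $R_p$ be the local rotation $\zeta\mapsto e^{2\pi i/m}\zeta$. Note that
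\begin{equation}\label{eq:monomial}
\partial_z\zeta^j=\tfrac jm\,\zeta^{j-m}.
\end{equation}
Thus, if $m$ does not divide $j$, repeated differentiation of $\zeta^j$ produces a pole.

\begin{definition}\label{def:regular}
A point $p\in\wS$ is \emph{regular} if $\Psi\circ R_p=\Psi$ near $p$, and \emph{singular} otherwise.
\end{definition}

The singular points are zeros of $\omega$, and they form a $\Gamma$-invariant set. The next lemma is \cite[Lemma 3.1]{PR} without the assumption of finite uniton number, and it is proved by the same computation.

\begin{lemma}\label{lem:metric}
There is a holomorphic map $v:\wS\to\mathfrak H\setminus\{0\}$ such that
\[
\partial_\zeta\partial_{\bar\zeta}\log\|v\|^2=\tr A_\zeta A_\zeta^* ,
\]
and such that $v(x)$ and $v(y)$ are proportional if and only if $\Psi(x)=\Psi(y)$.
\end{lemma}

\begin{proof}
Let $W=\Psi\mathcal H_+$. For $h\in\mathcal H_+$ with constant Fourier coefficient $h_0$, equation \eqref{eq:family} gives
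\[
\pi_W^\perp\partial_{\bar\zeta}(\Psi h)=0,\qquad
\pi_W^\perp\partial_{\zeta}(\Psi h)=\Psi\lambda^{-1}A_\zeta h_0 .
\]
So $W:\wS\to\Gr(\mathcal H)$ is holomorphic. As $\Psi$ acts unitarily, the squared Hilbert--Schmidt norm of $\partial_\zeta W$ is $\tr A_\zeta A_\zeta^*$. Compose $W$ with the Pl\"ucker embedding. The resulting curve has a nowhere vanishing holomorphic lift $v$, because holomorphic line bundles on the noncompact surface $\wS$ are trivial. The last assertion follows from the injectivity statements in Section \ref{sec:prelim}.
\end{proof}

We now treat $z$ and $\bar z$ as independent variables. Give $\wS\times\wS$ the complex structure which is conjugated on the second factor. Let $\partial_z$ act on the first variable and $\partial_{\bar z}$ on the second, and put
\[
\tau(x,y)=\langle v(x),v(y)\rangle,\qquad \mu=\partial_z\partial_{\bar z}\log\tau .
\]
The function $\tau$ is holomorphic, and it is positive on the diagonal. Hence $\mu$ is meromorphic on all of $\wS\times\wS$, and
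\begin{equation}\label{eq:mu}
\mu(x,x)=\tr a(x)a(x)^*,\qquad \mu(y,x)=\overline{\mu(x,y)} .
\end{equation}

\begin{lemma}\label{lem:rigidity}
\begin{enumerate}
\item If $\mu(R_px,y)=\mu(x,y)$ identically, then $p$ is regular.
\item If $p$ is regular, then $a$ is bounded near $p$.
\item If $\mu(\gamma x,y)=\mu(x,y)$ identically for every $\gamma$ in a subgroup $\Gamma'\subset\Gamma$, then $\rho(\Gamma')$ is abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be $R_p$ in case (1), or an element of $\Gamma'$ in case (3). Since $T^*\omega=\omega$, the hypothesis says that
\[
\theta_T=\partial_{\bar z}\log\frac{\tau(Tx,y)}{\tau(x,y)}
\]
does not depend on $x$. Suppose that $\theta_T=0$. Then for each $x$ there is a number $c(x)$ with $\tau(Tx,y)=c(x)\tau(x,y)$ for all $y$. The vector $v(Tx)-c(x)v(x)$ is orthogonal to every $v(y)$ and lies in their span, so it vanishes. By Lemma \ref{lem:metric}, $\Psi\circ T=\Psi$.

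For $T=R_p$, evaluation at $x=p$ gives $\theta_T=0$, which proves (1). In case (3) we have $\theta_{\gamma\gamma'}=\theta_\gamma+\theta_{\gamma'}$. Hence $\theta_\gamma=0$, and so $\rho(\gamma)=I$, for every $\gamma\in[\Gamma',\Gamma']$.

For (2), the normalized lift $v/\tau(\cdot,p)$ is $R_p$-invariant by Lemma \ref{lem:metric}. It is therefore a nowhere vanishing holomorphic function $\hat v$ of $z$ near $z(p)$. Thus $\tr aa^*=\partial_z\partial_{\bar z}\log\|\hat v\|^2$ is bounded.
\end{proof}

\section{Extended solutions with algebraic metric}\label{sec:algebraic}

Let $\mathcal F$ be the field of meromorphic functions on $\wS\times\wS$ generated over $\C$ by all the derivatives $\partial_z^i\partial_{\bar z}^j\mu$, $i,j\geq0$. Fix $p\in\wS$, with $\zeta$ and $m$ as above, and put $t=\overline{\zeta(y)}$. Every nonzero $h\in\mathcal F$ has a Laurent expansion along $\wS\times\{p\}$,
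\[
h(x,y)=\sum_{j\geq l}h_j(x)\,t^j,\qquad h_l\not\equiv0,
\]
whose coefficients are meromorphic on $\wS$. We call $l=\ord h$ the \emph{order} of $h$, and $h_l$ its \emph{leading coefficient}. The derivation $\partial_z$ acts on the coefficients, while $\partial_{\bar z}t^j=\frac jm t^{j-m}$. Let $\mathcal K$ be the field generated by the leading coefficients of all nonzero elements of $\mathcal F$.

\begin{lemma}\label{lem:leading}
Let $T$ be a nonconstant holomorphic map from a connected open subset of $\wS$ to $\wS$. If $c\circ T=c$ for all $c\in\mathcal K$, then $h(Tx,y)=h(x,y)$ for all $h\in\mathcal F$.
\end{lemma}

\begin{proof}
Write $h^T(x,y)=h(Tx,y)$. By hypothesis, $h^T/h=1+O(t)$ for all $h\in\mathcal F^\times$. Suppose that some of these quotients differ from $1$, and let $\delta\geq1$ be the least order of $h^T/h-1$, for $h\in\mathcal F^\times$. Then
\[
h^T/h=1+D(h)\,t^\delta+O(t^{\delta+1}),
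\]
where $D(hh')=D(h)+D(h')$ and $D$ is not identically zero.

Let $\ell=\partial_{\bar z}h/h\in\mathcal F$. Logarithmic differentiation gives
\[
\ell=\frac{\ord h}{m}\,t^{-m}+O(t^{1-m}),\qquad
\ell^T-\ell=\frac\delta m\,D(h)\,t^{\delta-m}+O(t^{\delta-m+1}).
\]
If $\ell\neq0$, we also have $\ell^T-\ell=\ell\,\big(D(\ell)t^\delta+O(t^{\delta+1})\big)$. We compare coefficients of $t^{\delta-m}$. If $\ord h=0$, we obtain $D(h)=0$. So $D$ factors through $\ord$, that is, $D=D_0\ord$ for a fixed function $D_0$ of $x$. If $\ord h\neq0$, then $\ord\ell=-m$, and we obtain
\[
\delta D_0\ord h=-mD_0\ord h .
\]
Hence $D=0$, a contradiction.
\end{proof}

We shall work under the following hypothesis:
\begin{equation}\label{eq:hyp}
\parbox{0.8\textwidth}{near some point of $\Sigma$ there are real-analytic coordinates $x_1,x_2$ in which the coefficients of $\omega$ and the function $\tr aa^*$ are algebraic.}
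\end{equation}

\begin{theorem}\label{thm:abelian}
Assume \eqref{eq:hyp}. If there is a singular point, then $\rho(\Gamma')$ is abelian for some subgroup $\Gamma'\subset\Gamma$ of finite index.
\end{theorem}

\begin{proof}
Adjoin to $\C(x_1,x_2)$ the function $\tr aa^*$ and the coefficients of $\omega$ and $\bar\omega$. The result is a finite extension which is stable under $\partial_z$ and $\partial_{\bar z}$. The diagonal is totally real of maximal dimension in $\wS\times\wS$, so restriction to it is injective on meromorphic functions. By \eqref{eq:mu}, this embeds $\mathcal F$ in the finite extension. Thus $\mathcal F$ is finitely generated over $\C$, of transcendence degree at most two.

Let $p$ be a singular point, and use it to define $\ord$ and $\mathcal K$.

\smallskip
\textbf{Step 1. Some element of $\mathcal F$ has nonzero order.}
Otherwise no derivative $\partial_{\bar z}^j\mu$ has a pole along $t=0$. By \eqref{eq:monomial}, only powers of $t^m$ then occur in $\mu$, so $\mu(x,R_py)=\mu(x,y)$. By \eqref{eq:mu} and Lemma \ref{lem:rigidity}(1), $p$ would be regular.

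\smallskip
\textbf{Step 2. The field $\mathcal K$ is a function field in one variable.}
Choose $w\in\mathcal F$ of least positive order $r$, and let
\[
\mathcal K_0=\{h_0: h\in\mathcal F,\ \ord h\geq0\}
\]
be the residue field. It is stable under $\partial_z$, and $\mathcal K=\mathcal K_0(w_r)$. Since
\[
\partial_{\bar z}^{\,r}(w^m)=r!\,w_r^m+O(t),
\]
we have $w_r^m\in\mathcal K_0$, so $\mathcal K$ is finite over $\mathcal K_0$. If $\mathcal K_0=\C$, then $\mathcal K=\C$, and Lemmas \ref{lem:leading} and \ref{lem:rigidity}(1), with $T=R_p$, would make $p$ regular. Hence there is $u\in\mathcal F$ of order zero with $u_0$ nonconstant.

For polynomials $P_j$ not all zero, the sum $\sum_jP_j(u)w^j$ has leading coefficient $P_i(u_0)w_r^i\neq0$, where $i$ is the least index with $P_i\neq0$. Thus $u$ and $w$ are algebraically independent, and the residue field of $\C(u,w)$ is $\C(u_0)$. By the first paragraph, $\mathcal F$ is finite over $\C(u,w)$. The degree of a residue field extension is at most that of the field extension, so $\mathcal K_0$ and $\mathcal K$ are finite over $\C(u_0)$.

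\smallskip
\textbf{Step 3. A subgroup of finite index fixes $\mathcal K$ pointwise.}
By Step 2, there are a closed Riemann surface $C$ and a nonconstant holomorphic map $\sigma:\wS\to C$ such that $\mathcal K$ is the pullback of the function field of $C$. Both $u_0$ and $\partial_zu_0$ belong to $\mathcal K$, so
\[
\omega=\frac{du_0}{\partial_zu_0}=\sigma^*\beta
\]
for a meromorphic $1$-form $\beta\not\equiv0$ on $C$.

We claim that $\sigma$ sends every singular point $p'$ to a zero of $\beta$. The point $\sigma(p')$ is not a pole, because $\omega$ is holomorphic. If it were not a zero either, a primitive of $\beta$ would be a local coordinate there, and $\sigma$ would be a function of $z$ near $p'$. Then $R_{p'}$ would fix every element of $\mathcal K$, and $p'$ would be regular by Lemmas \ref{lem:leading} and \ref{lem:rigidity}(1). This proves the claim.

All the points $\gamma p$, $\gamma\in\Gamma$, are singular. So each map $\sigma\circ\gamma$ sends $p$ to one of the finitely many zeros of $\beta$. At each zero fix a centred coordinate $s$ with $\beta=d(s^l)$. Since $(\sigma\circ\gamma)^*\beta=\omega$, we have $(s\circ\sigma\circ\gamma)^l=\zeta^m$ near $p$. This leaves finitely many possibilities for the germ of $\sigma\circ\gamma$ at $p$, and hence for the map $\sigma\circ\gamma$. Therefore $\Gamma'=\{\gamma:\sigma\circ\gamma=\sigma\}$ has finite index.

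\smallskip
By Lemma \ref{lem:leading}, $\mu(\gamma x,y)=\mu(x,y)$ for all $\gamma\in\Gamma'$. Lemma \ref{lem:rigidity}(3) completes the proof.
\end{proof}

\begin{lemma}\label{lem:killing}
Suppose that, away from the zeros of $\omega$, the matrix $a$ is conjugate to a fixed diagonal matrix $J$. If $\rho(\Gamma')$ is abelian for a subgroup $\Gamma'\subset\Gamma$ of finite index, then every point is regular.
\end{lemma}

\begin{proof}
By a \emph{Killing field} we mean a formal Laurent series $\xi$ in $\lambda$, with matrix-valued coefficients and finitely many negative powers, such that $d\xi+[\alpha_\lambda,\xi]=0$. Products of Killing fields are Killing fields, and the trace of a Killing field is a constant element of $\C((\lambda))$.

\smallskip
\textbf{A global Killing field.}
The surface $\Sigma'=\wS/\Gamma'$ is closed. Fix $\lambda\in S^1$. The commuting unitary matrices $\rho(\gamma)(\lambda)$, $\gamma\in\Gamma'$, are simultaneously diagonalizable, so they commute with a matrix $\Delta$ having $N$ distinct eigenvalues. Then $\Psi_\lambda^{-1}\Delta\Psi_\lambda$ is a $d_\lambda$-parallel endomorphism on $\Sigma'$ with distinct eigenvalues.

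By \eqref{eq:holA}, every $d_\lambda$-parallel endomorphism $X$ satisfies
\[
\nabla_{\bar\zeta}\nabla_\zeta X=-[A_\zeta,[A_\zeta^*,X]] .
\]
This elliptic equation does not involve $\lambda$. Its solutions on $\Sigma'$ are real-analytic and form a finite-dimensional space $\mathcal V$. For $X\in\mathcal V$, the condition $dX+[\alpha_\lambda,X]=0$ is a finite linear system whose coefficients are Laurent polynomials in $\lambda$. A polynomial basis of its solutions over $\C(\lambda)$ specializes to a basis of solutions for all but finitely many values of $\lambda$. Hence there is a Killing field $\xi\in\mathcal V[\lambda]$ with distinct eigenvalues at one value of $\lambda$. Its discriminant
\[
\det\big(\tr\xi^{i+j}\big)_{0\leq i,j<N}
\]
is a nonzero element of $\C[\lambda]$.

\smallskip
\textbf{A local Killing field with leading term $a$.}
Work in a small disc where $\omega\neq0$. There is a formal gauge transformation $G=G_0+\lambda G_1+\cdots$, with $G_0^{-1}aG_0=J$, which brings the $z$-component of $d_\lambda$ to the form
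\[
\partial_z+\lambda^{-1}J+B,\qquad B=\sum_{j\geq0}\lambda^jB_j,\qquad [J,B]=0 .
\]
Indeed, a further gauge transformation $I+\lambda^{j+1}X$ adds $[J,X]$ to $B_j$ and leaves the lower coefficients unchanged, and $\operatorname{ad}J$ is semisimple.

Let $Y$ be a formal Laurent series such that $\partial_zY+[\lambda^{-1}J+B,Y]$ commutes with $J$. Then $Y$ commutes with $J$. Otherwise, the lowest nonzero coefficient of the component of $Y$ in the image of $\operatorname{ad}J$ would also lie in the kernel of $\operatorname{ad}J$. This observation applies to $Y=G^{-1}\xi G$. By flatness, it also applies to the $\bar z$-component of the transformed connection form. It follows that
\[
\eta=GJG^{-1}=a+\lambda\eta_1+\lambda^2\eta_2+\cdots
\]
is a Killing field which commutes with $\xi$.

\smallskip
\textbf{Extension over the zeros of $\omega$.}
As $\xi$ has nonzero discriminant, at each point of the disc we can write $\eta=\sum_{i=0}^{N-1}c_i\xi^i$ with $c_i\in\C((\lambda))$. The $c_i$ are determined by the equations $\sum_ic_i\tr\xi^{i+j}=\tr(\eta\xi^j)$, so they do not depend on the point. This formula extends every coefficient $\eta_j$, including $\eta_0=a$, real-analytically to $\Sigma'$. Away from the zeros of $\omega$, the Killing equation reads
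\[
\partial_z\eta_j=[\eta_0,\eta_j-\eta_{j+1}],\qquad
\partial_{\bar z}\eta_j=[\eta_0^*,\eta_{j-1}-\eta_j],\qquad \eta_{-1}=0 .
\]
So the ring generated by the entries of the $\eta_j$ and their conjugates is stable under $\partial_z$ and $\partial_{\bar z}$. In particular, all the derivatives $\partial_z^ja$ and $\partial_{\bar z}^ja$ are real-analytic at every point $p$. By \eqref{eq:monomial}, the Taylor series of $a$ at $p$ involves only $\zeta^m$ and $\bar\zeta^m$. Hence $R_p^*A=A$. The maps $\Psi\circ R_p$ and $\Psi$ solve the same equation and agree at $p$, so they coincide.
\end{proof}

Theorem \ref{thm:abelian} and Lemma \ref{lem:killing} together yield:

\begin{corollary}\label{cor:regular}
If \eqref{eq:hyp} holds and $a$ takes values in the conjugacy class of a diagonal matrix, then there are no singular points.
\end{corollary}

\section{Algebraic minimal surfaces in $S^n$ and $\CP^n$}\label{sec:main}

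\subsection{Closed surfaces}

Let $\phi:M\to\CP^n$ be a nonisotropic harmonic map of a closed Riemann surface, with $A$, $k$ and $q$ as in Section \ref{sec:cpn}. Choose a finite branched cover $\Sigma\to M$ on which $q=\omega^k$ for a holomorphic $1$-form $\omega$. We pull everything back to $\Sigma$ and use the notation of Section \ref{sec:reduction}.

\begin{theorem}\label{thm:factor}
Suppose that, in some local real-analytic coordinates on $M$, the entries of $\pi_0$ and the coefficients of some conformal metric are algebraic. Then:
\begin{enumerate}
\item $d\phi$ vanishes at every zero of $q$ on $M$;
\item $\phi=\hat\phi\circ z$ on $\wS$, where $\hat\phi:\C\to\CP^n$ is a harmonic map whose differential vanishes nowhere.
\end{enumerate}
\end{theorem}

\begin{proof}
We first verify \eqref{eq:hyp}, near a generic point. There is a vector field $Z=\partial/\partial x_1+b\,\partial/\partial x_2$ of type $(1,0)$, and $b$ is algebraic because $Z$ is null for the metric. With $T_j=(I-\pi_{L_j})(Z\pi_{L_j})$, we have
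\[
\pi_{L_{j+1}}=T_jT_j^*/\tr(T_jT_j^*).
\]
So every $\pi_j$ has algebraic entries, and by \eqref{eq:A} so does $A(Z)$. Now $\omega(Z)^k=\frac1k\tr A(Z)^k$ and $\omega(\bar Z)=0$. Hence $\omega$ has algebraic coefficients, and $a=A(Z)/\omega(Z)$ has algebraic entries.

By Section \ref{sec:cpn}, $a$ is diagonalizable with constant eigenvalues. Corollary \ref{cor:regular} shows that every point is regular. By Lemma \ref{lem:rigidity}(2), $a$ is bounded on $\Sigma$. Then \eqref{eq:dpi} gives $|d\phi|\leq \mathrm{const}\cdot|q|^{1/k}$ on $M$, which proves (1).

Let $p\in\wS$. Regularity gives $R_p^*A=A$. So $\pi_0\circ R_p$ and $\pi_0$ both solve \eqref{eq:dpi}, and they coincide because they agree at $p$. Thus $\phi=\hat\phi_p\circ z$ near $p$. The map $\hat\phi_p$ is harmonic with bounded differential on a punctured neighbourhood of $z(p)$. By the removable singularity theorem it is smooth, hence real-analytic, at $z(p)$.

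Since $\Sigma$ is compact, there is $\epsilon>0$ such that each germ $\hat\phi_p$ extends to the disc of radius $\epsilon$ about $z(p)$, and all germs of the extension are again of the form $\hat\phi_{p'}$. So $\hat\phi_p$ continues analytically along every path in $\C$, and the monodromy theorem gives $\hat\phi$. The holomorphic differential of $\hat\phi$ is $dz^k$, which has no zeros. Hence the first arrow $E_0\to E_1$ of its diagram never vanishes, and neither does $d\hat\phi$.
\end{proof}

\begin{theorem}\label{thm:closed}
A minimal immersion of a closed surface of negative Euler characteristic into $S^n$ or $\CP^n$ is algebraic if and only if it is superminimal.
\end{theorem}

\begin{proof}
We may assume that the surface is oriented and that the target is $\CP^n$. One implication is \eqref{eq:super}. Suppose that the immersion is algebraic and not superminimal. Theorem \ref{thm:factor} applies, with the induced metric, and shows that $q$ has no zeros. This is impossible in genus at least two.
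\end{proof}

The following consequence applies to the cones of higher genus constructed by M. Haskins and N. Kapouleas \cite{HK}.

\begin{corollary}
A special Lagrangian cone in $\C^3$ over a closed immersed surface of genus at least two lies in no real algebraic set of dimension three.
\end{corollary}

\begin{proof}
Otherwise the link $f$, which is a minimal Legendrian surface in $S^5$, is algebraic. It projects to an algebraic minimal immersion into $\CP^2$, which is superminimal by Theorem \ref{thm:closed}. The vectors $f,f_\zeta,f_{\bar\zeta}$ form an orthogonal frame of $\C^3$, with $L_0=\C f$ and $L_1=\C f_\zeta$. If the cubic form $\langle f_{\zeta\zeta},f_{\bar\zeta}\rangle$ were not identically zero, we would have $L_2=\C f_{\bar\zeta}$ and $L_3=L_0$. So it vanishes, and the link is totally geodesic. This contradicts the assumption on the genus.
\end{proof}

\subsection{Surfaces without global hypotheses}

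We say that a minimal surface \emph{continues to} another if their images share an open piece of surface.

\begin{lemma}\label{lem:compact}
Let $X$ be $S^n$ or $\CP^n$. Every algebraic minimal surface in $X$ continues to a branched minimal immersion of a closed Riemann surface.
\end{lemma}

\begin{proof}
The space $X$ is a real algebraic subset of a round sphere in some $\R^d$, and it carries a multiple of the induced metric. The Zariski closure of the given surface in $\CP^d\supset\R^d$ is an irreducible complex surface defined over $\R$, all of whose real points lie in $X$. By resolution of singularities, it is the image of a smooth projective surface $Y$ under a birational morphism $F$, both defined over $\R$. An open piece of the given surface lifts to a connected component $M_1$ of the compact surface $Y(\R)$. By analyticity, $F:M_1\to X$ is minimal wherever it is an immersion.

Let $P\subset X$ be the image of the set where $F|_{M_1}$ is not an immersion. We claim that $P$ is finite. If not, that semialgebraic set contains an analytic arc which is immersed by $F$. Choose analytic coordinates $(y_1,y_2,\dots)$ on $X$ in which the image of the arc is the $y_1$-axis. Among $y_2\circ F,y_3\circ F,\dots$, we may suppose that $y_2\circ F$ has the least vanishing order $r$ along the arc. Then $r\geq2$. Near a generic point of the arc, after changing the sign of $y_2$ if necessary, there are analytic coordinates $(s,t)$ such that
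\[
F(s,t)=\Big(s,\ t^r,\ \sum_{j\geq r}c_j(s)t^j\Big).
\]
For $t>0$ the image is the graph of the vector-valued function $u=\sum_jc_j(y_1)y_2^{j/r}$. It satisfies the minimal surface system
\[
\sum_{i,l=1}^2g^{il}(y,u,Du)\,\partial_i\partial_lu=b(y,u,Du),
\]
where $g^{il}$ and $b$ are analytic and $(g^{il})$ is positive definite. Suppose that $c_j\not\equiv0$ for some $j$ not divisible by $r$. Take the least such $j$, and put $\kappa=j/r>1$. The expansions of $u$ and $Du$ in powers of $y_2$ have nonnegative exponents, and their nonintegral exponents are at least $\kappa-1$. So the only term of exponent $\kappa-2$ in the system is
\[
\kappa(\kappa-1)\,g^{22}\big|_{y_2=0}\,c_j(y_1)\,y_2^{\kappa-2},
\]
which is absurd. Hence $F$ is an analytic function of $(s,t^r)$. Its complexification is then at least $r$-to-one on a nonempty open subset of $Y$, contrary to birationality. This proves the claim.

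Let $M_2$ be a component of $M_1\setminus F^{-1}(P)$ which meets the lifted piece. If it is not orientable, replace it by its orientable double cover. Being semialgebraic, or a double cover of a semialgebraic surface, $M_2$ has finite topological type. The map $F:M_2\to X\setminus P$ is a proper minimal immersion, so along each annular end it tends to a point $x_0\in P$.

By Crofton's formula and B\'ezout's theorem, the area of $\{|F-x_0|<\varrho\}$ is at most a constant times $\varrho^2$, for all $\varrho>0$. Consider the function which is $1$ for $|F-x_0|\leq\epsilon^2$, is $0$ for $|F-x_0|\geq\epsilon$, and is affine in $\log|F-x_0|$ in between. Its Dirichlet integral is $O(1/|\log\epsilon|)$. So the end has infinite modulus, that is, it is conformally a punctured disc. The area is finite, and the removable singularity theorem extends $F$ over the punctures.
\end{proof}

\begin{theorem}\label{thm:local}
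Every algebraic minimal surface in $S^n$ or $\CP^n$, complete or not, continues to one of the following:
\begin{enumerate}
\item a branched superminimal immersion of a closed Riemann surface;
\item a minimal immersion of a torus.
\end{enumerate}
All surfaces of type \textup{(1)} are algebraic.
\end{theorem}

\begin{proof}
Lemma \ref{lem:compact} gives an algebraic branched minimal immersion $\phi$ of a closed Riemann surface, which we regard as a map to $\CP^n$. If it is not superminimal, Theorem \ref{thm:factor} gives $\phi=\hat\phi\circ z$. The map $\hat\phi$ is weakly conformal and its differential vanishes nowhere, so it is a minimal immersion. Hence the translations of $\C$ which preserve $\hat\phi$ form a discrete group. This group contains the periods of $\omega$. These do not lie on a real line, since otherwise some $\operatorname{Re}(cz)$ would be a nonconstant harmonic function on $\Sigma$. So $\hat\phi$ is doubly periodic. If the original target is $S^n$, then $\hat\phi$ takes values in $\R P^n$, and its lift to $S^n$ is again doubly periodic. The last statement is \eqref{eq:super}.
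\end{proof}

\section{Algebraic surfaces of constant mean curvature in $S^3$}\label{sec:three}

Theorem \ref{thm:factor} does not require $\phi$ to be conformal, so it also applies to Gauss maps. For the embedded case we use the theorem of S. Brendle \cite{Brendle} (for $H=0$) and of B. Andrews and H. Li \cite{AL}: an embedded torus of constant mean curvature $H$ in $S^3$ is invariant under the group of rotations fixing some great circle pointwise.

\begin{theorem}\label{thm:cmc}
Let $f$ be an algebraic immersion with constant mean curvature of a closed surface $M$ into $S^3$ or $\R^3$. Then $\chi(M)\geq0$. If $f$ is an embedding into $S^3$, then its image is a round sphere or is congruent to a product of two circles.
\end{theorem}

\begin{proof}
We may assume that $M$ is oriented and that $f$ is not totally umbilic. Let $\nu$ be the unit normal, $S_0$ the trace-free shape operator and $J_M$ the complex structure of $M$. In $\R^3$, where $H\neq0$, put $\phi=\nu$. In $S^3$, viewed as the unit quaternions, put $\phi=f^{-1}\nu$. The latter map is a component of the Gauss map of $M\to\R^4$, which takes values in $S^2\times S^2$. Gauss maps of Euclidean submanifolds with parallel mean curvature are harmonic \cite{RV}, so $\phi:M\to S^2=\CP^1$ is harmonic in both cases.

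Under an isometric identification of $TM$ with $\phi^*TS^2$, the differential $-d\phi$ equals $H+S_0$ in $\R^3$, and $H\pm J_M+S_0$ in $S^3$. Its complex-linear part never vanishes, and its antilinear part $S_0$ is not identically zero. Thus $d\phi$ has no zeros and $\phi$ is not weakly conformal. In particular, $\phi$ is not isotropic. Both $\phi$ and the metric induced by $f$ are algebraic in suitable local coordinates. By Theorem \ref{thm:factor}(1), $q$ has no zeros, so $M$ is a torus.

Now let $f$ be an embedding into $S^3$. By the theorem quoted above, it is a surface of rotation, and by the Poincar\'e--Hopf theorem it misses the axis. Write it as
\[
\big(\sqrt s\,e^{i\varphi},\ \sqrt{1-s}\,e^{i\theta}\big),
\]
where $\varphi$ is the angle of rotation and $(s,\theta)$ is the profile curve, parametrized by arclength. Invariance of the problem under translation in $\theta$ gives the first integral $\sqrt s\,(1-s)\theta'=Hs+c$, for a suitable sign of $H$ and a real constant $c$. Therefore
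\[
(s')^2=4Q(s),\qquad Q(s)=s(1-s)-(Hs+c)^2 .
\]
If $s$ is constant, the surface is a product of circles. Otherwise $s$ oscillates between two roots $0<s_1<s_2\leq1$ of $Q$, and
\[
d\theta=\frac{(Hs+c)\,ds}{2(1-s)\sqrt{sQ(s)}} .
\]
As the surface is algebraic, $e^{i\theta}$ is an algebraic function of $s$. Continuation along a loop around $[0,s_1]$ in the complex $s$-plane changes $\theta$ by
\[
\pm\,i\int_0^{s_1}\frac{(Hs+c)\,ds}{(1-s)\sqrt{-sQ(s)}} .
\]
On $(0,s_1)$ we have $Q<0$, that is, $(Hs+c)^2>s(1-s)>0$. So the integrand is real and has constant sign. Each turn around the loop therefore multiplies $e^{i\theta}$ by a positive number different from $1$, and $e^{i\theta}$ has infinitely many branches. This is a contradiction.
\end{proof}

Round spheres and products of circles are plainly algebraic. Taking $H=0$, and using Theorem \ref{thm:local} for the first statement, we obtain:

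\begin{corollary}\label{cor:S3}
Every algebraic minimal surface in $S^3$ continues to a great sphere or to an immersed minimal torus. A closed embedded minimal surface in $S^3$ is algebraic if and only if it is a great sphere or a Clifford torus. In particular, no nonempty open piece of a Lawson surface $\xi_{k,l}$ of genus $kl\geq2$ is algebraic.
\end{corollary}

\subsection*{AI disclosure}
This paper was written by an AI system. The proofs use no computer calculation, and they have not been independently refereed.

\begin{thebibliography}{99}

\bibitem{AL} B. Andrews and H. Li, \emph{Embedded constant mean curvature tori in the three-sphere}, J. Differential Geom. \textbf{99} (2015).

\bibitem{BdC} J. L. M. Barbosa and M. P. do Carmo, \emph{On regular algebraic surfaces of $\R^3$ with constant mean curvature}, J. Differential Geom. \textbf{102} (2016).

\bibitem{Brendle} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. \textbf{211} (2013).

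\bibitem{Bryant} R. L. Bryant, \emph{Conformal and minimal immersions of compact surfaces into the $4$-sphere}, J. Differential Geom. \textbf{17} (1982).

\bibitem{Burstall} F. E. Burstall, \emph{Harmonic tori in spheres and complex projective spaces}, J. Reine Angew. Math. \textbf{469} (1995).

\bibitem{BFPP} F. E. Burstall, D. Ferus, F. Pedit and U. Pinkall, \emph{Harmonic tori in symmetric spaces and commuting Hamiltonian systems on loop algebras}, Ann. of Math. \textbf{138} (1993).

\bibitem{BP} F. E. Burstall and F. Pedit, \emph{Dressing orbits of harmonic maps}, Duke Math. J. \textbf{80} (1995).

\bibitem{BW} F. E. Burstall and J. C. Wood, \emph{The construction of harmonic maps into complex Grassmannians}, J. Differential Geom. \textbf{23} (1986).

\bibitem{Calabi53} E. Calabi, \emph{Isometric imbedding of complex manifolds}, Ann. of Math. \textbf{58} (1953).

\bibitem{Calabi67} E. Calabi, \emph{Minimal immersions of surfaces in Euclidean spheres}, J. Differential Geom. \textbf{1} (1967).

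\bibitem{EW} J. Eells and J. C. Wood, \emph{Harmonic maps from surfaces to complex projective spaces}, Adv. Math. \textbf{49} (1983).

\bibitem{HK} M. Haskins and N. Kapouleas, \emph{Special Lagrangian cones with higher genus links}, Invent. Math. \textbf{167} (2007).

\bibitem{Heller} S. Heller, \emph{Higher genus minimal surfaces in $S^3$ and stable bundles}, J. Reine Angew. Math. \textbf{685} (2013).

\bibitem{Hsiang} W.-Y. Hsiang, \emph{Remarks on closed minimal submanifolds in the standard Riemannian $m$-sphere}, J. Differential Geom. \textbf{1} (1967).

\bibitem{KY} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. \textbf{132} (2010).

\bibitem{KPS} H. Karcher, U. Pinkall and I. Sterling, \emph{New minimal surfaces in $S^3$}, J. Differential Geom. \textbf{28} (1988).

\bibitem{Lawson} H. B. Lawson, Jr., \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970).

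\bibitem{Mok} N. Mok, \emph{Extension of germs of holomorphic isometries up to normalizing constants with respect to the Bergman metric}, J. Eur. Math. Soc. \textbf{14} (2012).

\bibitem{NTV} N. Nadirashvili, V. Tkachev and S. Vl\u adu\c t, \emph{Nonlinear elliptic equations and nonassociative algebras}, Math. Surveys Monogr. 200, Amer. Math. Soc., 2014.

\bibitem{PR} R. Pacheco and M. U. Rehman, \emph{Constantly curved minimal immersions of the two-sphere in unitary groups}, arXiv:2609.12962 (2026).

\bibitem{Perdomo} O. Perdomo, \emph{Characterization of order $3$ algebraic immersed minimal surfaces of $S^3$}, Geom. Dedicata \textbf{129} (2007).

\bibitem{PS} A. Pressley and G. Segal, \emph{Loop groups}, Oxford University Press, 1986.

\bibitem{RV} E. A. Ruh and J. Vilms, \emph{The tension field of the Gauss map}, Trans. Amer. Math. Soc. \textbf{149} (1970).

\bibitem{SU} J. Sacks and K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. \textbf{113} (1981).

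\bibitem{Segal} G. Segal, \emph{Loop groups and harmonic maps}, in Advances in homotopy theory, London Math. Soc. Lecture Note Ser. 139, Cambridge University Press, 1989.

\bibitem{Uhlenbeck} K. Uhlenbeck, \emph{Harmonic maps into Lie groups (classical solutions of the chiral model)}, J. Differential Geom. \textbf{30} (1989).

\bibitem{Wang} J. S. Wang, \emph{Degree $3$ algebraic minimal surfaces in the $3$-sphere}, Acta Math. Sci. Ser. B \textbf{32} (2012).

\end{thebibliography}

\end{document}
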